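# Big line bundles on threefolds need not have a Zariski decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a big line bundle on a smooth rational projective threefold that has no Zariski decomposition on any birational model, even with real coefficients. Three is the smallest possible dimension. The base locus is a cycle of four rational curves, and the obstruction is the return map around this cycle. We also construct, in higher dimension, a big line bundle whose diminished base locus is not Zariski closed, and a pseudoeffective line bundle with no weak Zariski decomposition.

## 1. Introduction

Let $M$ be a big $\mathbb Q$-divisor on a smooth projective variety $X$. A *Zariski decomposition* of $M$ is a birational morphism $\rho:Y\to X$, with $Y$ normal and projective, and a decomposition $\rho^*M=P+N$ into $\mathbb R$-Cartier divisors such that

$$P\text{ is nef},\qquad 0\le N\le\rho^*D\quad\text{for every effective }D\sim_{\mathbb Q}M. \tag{1}$$

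For big divisors, decompositions in the sense of Cutkosky–Kawamata–Moriwaki, of Fujita, and of Nakayama all satisfy (1). See [Pr] for these notions.

### Previous results

- On surfaces, Zariski decompositions exist (Zariski [Za], Fujita [Fu]).
- On threefolds, irrational coefficients may be needed (Cutkosky [Cu]).
- There is a big line bundle on a fourfold with no Zariski decomposition (Nakayama [Na, IV.2.10]). Nakayama also proved partial existence results on threefolds [Na, III.4].
- Lesieutre [Le] found a pseudoeffective $\mathbb R$-divisor on a threefold with no Zariski decomposition, even in a weak sense. Its class is irrational and not big. His big example is an $\mathbb R$-divisor on a fourfold. In both examples the diminished base locus is not closed. Boucksom and Jonsson [BJ] relate such examples to the failure of piecewise linearity for non-Archimedean Green's functions.

To my knowledge, no big counterexample was known on a threefold, even among $\mathbb R$-divisors.

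### The main result

Work over an algebraically closed field of any characteristic. Index the coordinates $x_i$ of $\mathbb P^3$ by $\mathbb Z/4$. The lines $\ell_i=\{x_i=x_{i+1}=0\}$ form a cycle of four edges of the coordinate tetrahedron. Choose a cubic surface $\{F=0\}$ that meets each $\ell_i$ in three distinct points, none of them a vertex.

For each $i$ and each $o\in\ell_i\cap\{F=0\}$, blow up $o$. Then blow up the line in which the exceptional plane meets the strict transform of $\{x_i=0\}$. This gives a smooth projective threefold $\pi:X\to\mathbb P^3$.

Let $\mathfrak n$ be the ideal sheaf cosupported at these twelve points, with stalks $\mathfrak n_o=(x_i)+\mathfrak m_o^2$. Then $\mathfrak n\mathcal O_X=\mathcal O_X(-E)$ for a divisor $E$. With $H=\pi^*\mathcal O(1)$, put
$$L=5H-E.$$
Let $C_i$ be the strict transform of $\ell_i$, and let $Z=\bigcup C_i$.

**Theorem A.**

1. *The line bundle $L$ is big, and its base locus is $Z$.*
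2. *$L$ has no Zariski decomposition. Neither does $L+A$, for any sufficiently small ample $\mathbb Q$-divisor $A$.*
3. *Let $\sigma(s)$ be the asymptotic vanishing order of $L$ for the monomial valuation along $\ell_0$ with weights $(s,1)$ on $(x_0,x_1)$. Then $\sigma(s)\le(s+1)/5$ for all $s>0$. Equality holds exactly at the positive root $\mu\approx1.5758$ of $\mu^3+2\mu^2-5\mu-1$, and $\sigma$ is differentiable there. In particular $\sigma$ is not piecewise affine, even if irrational break points are allowed.*

The preprint [Fl, Theorem 1.2] asserts that a Zariski decomposition exists on a threefold whenever the diminished base locus is a finite union of curves. Theorem A contradicts that assertion, since the diminished base locus of $L$ is $Z$. The proof of Theorem A, in Sections 2–6, is elementary and self-contained.

### A second result

Write $\mathbf B_-$ for the diminished base locus [ELMNP]. A *weak Zariski decomposition* [Bi] expresses a birational pullback, numerically, as a nef $\mathbb R$-divisor plus an effective one. Lesieutre proved the following statements for irrational classes. We obtain them for line bundles, with no attempt to optimize the dimensions.

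**Theorem B.** *Over $\mathbb C$ there exist:*

1. *a big line bundle $\xi$ on a smooth projective variety of dimension at most $27$, both defined over $\overline{\mathbb Q}$, such that $\mathbf B_-(\xi)$ is not Zariski closed;*
2. *a pseudoeffective line bundle, on a smooth projective variety of dimension at most $26$, with no weak Zariski decomposition.*

### The method

Our method resembles an argument of Bedford, Cantat and Kim [BCK]. They rule out regular models and invariant foliations for a pseudo-automorphism by passing to a closed cycle of four divisors built from the coordinate tetrahedron. The return map of that cycle is incompatible with finiteness: its dynamical degree has the wrong arithmetic type, and an edge of the tetrahedron has an infinite orbit.

For Theorem A we transport vanishing orders around a cycle of four edges. One step acts on exponents with linear part
$$(k,a,b)\longmapsto(a,\;b,\;5a+2b-k).$$
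Like the map of [BCK], this is built from a monomial involution and a cyclic shift. Its eigenvalues are cubic irrationals, and no single birational model can accommodate the resulting function $\sigma$. For Theorem B(1) we use the pseudo-automorphism of [BCK] itself and the infinite orbit of an edge.

Two other ideas are borrowed. Unrolling a cycle into an infinite periodic sequence is familiar from cusp singularities [Ts]. Detecting non-existence by an irrational locus of non-linearity goes back to Nakayama's example.

## 2. The threefold

Let $S_i\subset X$ be the strict transform of $\{x_i=0\}$. The map $\pi$ is an isomorphism near each vertex $p_i=\{x_{i-1}=x_i=x_{i+1}=0\}$. The curve $C_i\cong\mathbb P^1$ joins $p_i$ to $p_{i+1}$.

**Lemma 1.** *Along $C_i$, the surfaces $S_i$ and $S_{i+1}$ are smooth and meet transversally in $C_i$. Moreover*
$$S_{i-1}\cdot C_i=1,\quad S_i\cdot C_i=-5,\quad S_{i+1}\cdot C_i=-2,\quad S_{i+2}\cdot C_i=1,\quad L\cdot C_i=-1. \tag{2}$$
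*The line bundle $L$ is big, and $\operatorname{Bs}|L|=Z$.*

*Proof.* At a point $o\in\ell_i\cap\{F=0\}$, dehomogenize $(x_i,x_{i+1},F)$ to get local coordinates $(x,y,z)$. Then $\mathfrak n_o=(x,y^2,yz,z^2)$. After the first blow-up this becomes the ideal of the exceptional plane times the ideal of the second center. So $\mathfrak n\mathcal O_X$ is invertible.

The point of $C_i$ above $o$ is the origin of the chart with coordinates
$$(x',y',z)=(x/z^2,\;y/z,\;z).$$
In this chart $S_i=\{x'=0\}$, $S_{i+1}=\{y'=0\}$, and $E$ has equation $z^2$. There are three such points on $C_i$. Hence $S_i\cdot C_i=1-3\cdot2$, $S_{i+1}\cdot C_i=1-3$, and $L\cdot C_i=5-3\cdot2$. The surfaces $S_{i-1}$ and $S_{i+2}$ meet $C_i$ transversally, and only at $p_i$ and $p_{i+1}$ respectively. This proves (2), which implies $Z\subset\operatorname{Bs}|L|$.

Put $q_1=x_0x_2$, $q_2=x_1x_3$ and $h_j=x_{j-2}^2x_{j-1}x_j$. Consider the quintics
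$$Fq_1,\quad Fq_2,\quad q_1^2x_k,\quad q_2^2x_k,\quad h_jx_k\qquad(j,k\in\mathbb Z/4).$$
Those of the first four types lie in $\mathfrak m_o^2$. Each $h_j$ is divisible by $x_i$ or by $x_{i+1}^2$. So all these quintics lie in $\mathfrak n$ and give sections of $L$. The sections $q_1^2x_k$ define the birational map $\pi$, so $L$ is big.

Every base point lies over $\{q_1=q_2=0\}=\bigcup\ell_i$. It remains to consider a base point $w$ over one of the points $o$. Up to units at $o$, our quintics include $x$, $y^2$ and $yz$. None of these can generate the principal ideal $\mathfrak n\mathcal O_{X,w}$. So $z^2$ generates it, and $x/z^2$ and $y/z$ vanish at $w$. Thus $w$ is the origin of the chart above, and $w\in C_i$. ∎

The numbers in (2) are the coefficients of
$$\chi(T)=T^3-2T^2-5T+1.$$
Its values at $-2,-1,0,1,3,4$ are $-5,3,1,-5,-5,13$. So its roots are $-\mu,\nu,\theta$, with
$$0<\nu<1<\mu<2,\qquad 3<\theta<4.$$
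These algebraic integers are not integers, so they are irrational. The equation $\chi(-\mu)=0$ reads
$$\mu(2+\mu)=5+\mu^{-1}. \tag{3}$$

**Standing assumptions for Sections 3–6.** We fix a big $\mathbb Q$-divisor $M$ on $X$ whose stable base locus is contained in $Z$. We assume that there is a divisor
$$G=\sum g_iS_i,\quad g_i\in\mathbb Q_{>0},\qquad\text{with}\qquad G\cdot C_i=M\cdot C_i\ \text{ for all } i.$$

These assumptions hold for $M=L$, with all $g_i=1/5$. They also hold for $M=L+A$ when $A$ is a small ample $\mathbb Q$-divisor. Indeed, the circulant matrix $(S_j\cdot C_i)$ is invertible, because $\chi$ vanishes at no fourth root of unity. So the $g_i$ exist and are close to $1/5$.

## 3. Asymptotic vanishing orders

All valuations are real valuations of the function field that are trivial on the ground field. A valuation $v$ is evaluated on a Cartier divisor through a local equation at its center, and on $\mathbb R$-Cartier divisors by linearity. Set
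$$\sigma_v(M)=\inf\{v(D):0\le D\sim_{\mathbb Q}M\}.$$
Recall that an effective $\mathbb R$-Cartier divisor on a normal variety is a nonnegative real combination of effective Cartier divisors. In particular $v$ is nonnegative on it.

**Lemma 2.** *Let $\rho:Y\to X$ be birational, with $Y$ normal and projective. Suppose $\rho^*M=P+N$ with $P$ nef and $N$ effective, both $\mathbb R$-Cartier. Then $\sigma_v(M)\le v(N)$ for every $v$. For a Zariski decomposition, equality holds.*

*Proof.* By Kodaira's lemma, $\rho^*M\sim_{\mathbb Q}A_0+B$ with $A_0$ ample and $B$ effective. Fix a rational $\varepsilon\in(0,1)$. The class of
$$\rho^*M-(1-\varepsilon)N-\varepsilon B$$
is that of $(1-\varepsilon)P+\varepsilon A_0$, so it is ample. It stays ample when $N$ is replaced by a nearby effective $\mathbb Q$-Cartier divisor $N'$. The resulting ample $\mathbb Q$-divisor is $\mathbb Q$-linearly equivalent to an effective one that does not contain the center of $v$.

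Every effective divisor $\mathbb Q$-linearly equivalent to $\rho^*M$ is a pullback from $X$. Therefore $\sigma_v(M)\le(1-\varepsilon)v(N')+\varepsilon v(B)$. Let $N'\to N$ and then $\varepsilon\to0$. For a Zariski decomposition, (1) gives the opposite inequality. ∎

For $s>0$, let $v_{i,s}$ be the monomial valuation along $C_i$ with weight $s$ on $S_i$ and weight $1$ on $S_{i+1}$. We recall its standard description. At any closed point of $C_i$, take local coordinates $(x,y,z)$ in which $x$ and $y$ define $S_i$ and $S_{i+1}$. For a regular function with expansion $h=\sum h_{ab}(z)x^ay^b$,
$$v_{i,s}(h)=\min\{sa+b:h_{ab}\ne0\}.$$
Near $C_i$, the valuation ideal $\{v_{i,s}\ge c\}$ is the sum of the ideals $\mathcal O(-aS_i-bS_{i+1})$ with $sa+b\ge c$. If $s$ is irrational and $c=sa+b$, then
$$\{v_{i,s}\ge c\}/\{v_{i,s}>c\}\;\cong\;\mathcal O(-aS_i-bS_{i+1})|_{C_i}, \tag{4}$$
and the class of $h$ is given locally by $h_{ab}$.

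Define
$$\psi_i(s)=v_{i,s}(G)-\sigma_{v_{i,s}}(M)=sg_i+g_{i+1}-\sigma_{v_{i,s}}(M).$$
The function $s\mapsto\sigma_{v_{i,s}}(M)$ is finite, and it is an infimum of concave functions. So $\psi_i$ is convex and locally Lipschitz on $(0,\infty)$.

**Lemma 3.** *If $M$ has a Zariski decomposition, then $\psi_i$ is affine near every irrational $s_0>0$.*

*Proof.* Let $h$ be a nonzero rational function. Then $s\mapsto v_{i,s}(h)$ is a difference of two minima of finitely many functions $as+b$ with $a,b\in\mathbb Z$. Near the irrational number $s_0$ it is therefore a single such function. If it is nonnegative at $s_0$, it is either positive there or identically zero nearby. In both cases it is nonnegative near $s_0$.

Let $\rho^*M=P+N$ be a Zariski decomposition on $Y$. Choose an affine open set $\operatorname{Spec}R\subset Y$ that contains the generic point of the center of $v_{i,s_0}$ and on which $N=\sum c_j\operatorname{div}(f_j)$. Apply the previous paragraph to finitely many generators of $R$. It shows that $v_{i,s}$ is centered in $\operatorname{Spec}R$ for all $s$ near $s_0$. For such $s$, Lemma 2 gives
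$$\sigma_{v_{i,s}}(M)=v_{i,s}(N)=\sum c_j\,v_{i,s}(f_j),$$
which is affine near $s_0$. ∎

We will show that $\psi_i(\mu)\le0$, while $\psi_i(s)>0$ for every $s\ne\mu$.

## 4. Going around the cycle

**Proposition 4.** *Let $r,t>0$ and $s=(5+r^{-1})/(2+t)$. Every effective $\mathbb Q$-divisor $D$ on $X$ satisfies*
$$r^{-1}v_{i-1,r}(D)+v_{i+1,t}(D)\le(2+t)\,v_{i,s}(D)+D\cdot C_i. \tag{5}$$
*Consequently*
$$(2+t)\,\psi_i(s)\le r^{-1}\psi_{i-1}(r)+\psi_{i+1}(t). \tag{6}$$

*Proof.* By homogeneity and continuity we may assume that $D$ is integral and $s$ is irrational. Write $v_{i,s}(D)=sa+b$. By (4), the equation of $D$ induces a nonzero section of $\mathcal O(D-aS_i-bS_{i+1})|_{C_i}$. Let $k$ and $l$ be its vanishing orders at $p_i$ and $p_{i+1}$. Computing the degree of this line bundle with (2) gives
$$k+l\le5a+2b+D\cdot C_i.$$

The monomial $x_{i-1}^kx_i^ax_{i+1}^b$ occurs in the Taylor expansion of a local equation of $D$ at $p_i$. The monomial $x_i^ax_{i+1}^bx_{i+2}^l$ occurs at $p_{i+1}$. Hence
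$$v_{i-1,r}(D)\le rk+a,\qquad v_{i+1,t}(D)\le tb+l.$$
So the left side of (5) is at most
$$k+l+r^{-1}a+tb\le(5+r^{-1})a+(2+t)b+D\cdot C_i=(2+t)(sa+b)+D\cdot C_i.$$
This proves (5).

For $D=G$, both sides of (5) equal $g_{i-1}+r^{-1}g_i+tg_{i+1}+g_{i+2}$. Taking infima over effective $D\sim_{\mathbb Q}M$ in (5) gives
$$r^{-1}\sigma_{v_{i-1,r}}(M)+\sigma_{v_{i+1,t}}(M)\le(2+t)\,\sigma_{v_{i,s}}(M)+M\cdot C_i.$$
Subtract this from the equality for $G$. Since $G\cdot C_i=M\cdot C_i$, we get (6). ∎

**Corollary 5.** *$\psi_i(\mu)\le0$ for all $i$.*

*Proof.* By (3) we may take $r=s=t=\mu$ in (6). Choose $i\in\mathbb Z/4$ with $\psi_i(\mu)$ maximal. Then
$$(2+\mu)\psi_i(\mu)\le(1+\mu^{-1})\psi_i(\mu).$$
Since $2+\mu>1+\mu^{-1}$, the maximum is at most $0$. ∎

## 5. Unrolling the cycle

We now index by $n\in\mathbb Z$, keeping $S_n$, $C_n$ and $g_n$ periodic modulo $4$. The sequence in the next proposition need not be periodic.

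**Proposition 6.** *Let $(u_n)_{n\in\mathbb Z}$ be nonnegative rational numbers with*
$$u_{n-1}-5u_n-2u_{n+1}+u_{n+2}=M\cdot C_n\qquad\text{for all }n. \tag{7}$$
*Then $\sigma_{v_{n,s}}(M)\le su_n+u_{n+1}$ for all $n$ and all $s>0$.*

*Proof.* Choose $m>0$ such that $mM$ is integral, $\operatorname{Bs}|mM|\subset Z$, and $mu_0,mu_1,mu_2$ are integers. By (7), every $mu_n$ is then an integer. Let $\mathfrak b$ be the base ideal of $|mM|$. Define effective divisors
$$G_n=u_{n-1}S_{n-1}+u_nS_n+u_{n+1}S_{n+1}+u_{n+2}S_{n+2}.$$
By (2) and (7),
$$G_n\cdot C_n=M\cdot C_n. \tag{8}$$

*Step 1: an ideal sheaf.* For $i\in\mathbb Z/4$ put
$$\mathfrak a_i=\mathfrak b+\sum_{n\equiv i\ (\mathrm{mod}\ 4)}\mathcal O_X(-mG_n),\qquad U_i=X\setminus S_{i+2}.$$
Each $\mathfrak a_i$ is coherent because $X$ is noetherian. The $U_i$ cover $X$.

The divisor $G_{n+1}-G_n$ is a multiple of $S_{n+3}$. So $\mathfrak a_i=\mathfrak a_{i+1}$ on $U_{i+1}$. The set $U_i\cap U_{i+2}$ misses $Z$, because $Z\subset S_i\cup S_{i+2}$. On that set $\mathfrak b$ is the unit ideal, and hence so are $\mathfrak a_i$ and $\mathfrak a_{i+2}$.

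The sheaves $\mathfrak a_i|_{U_i}$ therefore glue to an ideal sheaf $\mathfrak a\supset\mathfrak b$ on $X$. It equals $\mathfrak a_i$ on $U_i\cup U_{i+1}$. This open set contains all of $C_i$, since $\ell_i$ and $\ell_{i+2}$ are disjoint.

*Step 2: a nef divisor.* Let $\rho:Y\to X$ be the normalized blow-up of $\mathfrak a$, and write $\mathfrak a\mathcal O_Y=\mathcal O_Y(-\Delta)$. We claim that $m\rho^*M-\Delta$ is nef.

Let $B\subset Y$ be an irreducible curve with generic point $\eta$. The ideal $\mathfrak a\mathcal O_{Y,\eta}$ is principal, so any generating set of it contains a generator. There are two cases.

Suppose it is generated by the equation of some $D\in|mM|$. This always happens when $\rho(B)\not\subset Z$. Then $\rho^*D-\Delta$ is effective and does not contain $B$. So $(m\rho^*M-\Delta)\cdot B\ge0$.

Otherwise $\rho(B)\subset C_i$ for some $i$, and the ideal is generated by the equation of $mG_n$ for some $n\equiv i$. Then $m\rho^*G_n-\Delta$ is effective on the neighbourhood $\rho^{-1}(U_i\cup U_{i+1})$ of $B$, and it does not contain $B$. The cycle $\rho_*B$ is a multiple of $C_i$, possibly zero. So (8) gives
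$$(m\rho^*M-\Delta)\cdot B=(m\rho^*G_n-\Delta)\cdot B\ge0.$$
This proves the claim.

*Step 3.* Apply Lemma 2 with $N=\Delta/m$. Near $C_n$ we have $\mathcal O(-mG_n)\subset\mathfrak a$. Hence
$$\sigma_{v_{n,s}}(M)\le v_{n,s}(\Delta)/m\le v_{n,s}(G_n)=su_n+u_{n+1}.\qquad∎$$

**Corollary 7.** *$\psi_i(s)>0$ for all $i$ and all positive $s\ne\mu$.*

*Proof.* Represent $i$ by an integer. The real solutions of the homogeneous version of (7) are
$$w_n=\alpha\theta^n+\beta(-\mu)^n+\gamma\nu^n.$$
We want a solution with
$$\alpha>0,\qquad\gamma>0,\qquad sw_i+w_{i+1}<0.$$
The $\beta$-term contributes $\beta(-\mu)^i(s-\mu)$ to $sw_i+w_{i+1}$. Since $s\neq\mu$, we can choose $\beta=\pm1$ to make this negative, and then take $\alpha,\gamma>0$ small.

These three conditions are open. Solutions with rational $w_0,w_1,w_2$ are dense and have all their terms rational. So we may assume that every $w_n$ is rational.

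Because $\nu<\mu<\theta$, the $\alpha$-term dominates as $n\to+\infty$ and the $\gamma$-term dominates as $n\to-\infty$. Thus $w_n<0$ for only finitely many $n$. All $g_n$ are positive, so $u_n=g_n+\varepsilon w_n$ is nonnegative for every $n$ when $\varepsilon>0$ is a small rational number. This sequence satisfies (7). Proposition 6 now gives
$$\psi_i(s)\ge-\varepsilon(sw_i+w_{i+1})>0.\qquad∎$$

## 6. Proof of Theorem A

Part (1) is contained in Lemma 1.

By Corollaries 5 and 7 and continuity, $\psi_i(\mu)=0$ and $\psi_i>0$ elsewhere. So $\psi_i$ is not affine near the irrational number $\mu$. By Lemma 3, $M$ has no Zariski decomposition. Taking $M=L$ and $M=L+A$ proves part (2).

For part (3), take $M=L$, so that $\psi_0(s)=(s+1)/5-\sigma(s)$. The inequality and its equality case have just been proved. For differentiability, set
$$\kappa=\max_i\ \limsup_{s\to\mu}\frac{\psi_i(s)}{|s-\mu|}.$$
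This is finite because the $\psi_i$ are locally Lipschitz. Put $r=\mu$ in (6). By (3) we have $s=\mu(2+\mu)/(2+t)$, and so $|s-\mu|=\mu|t-\mu|/(2+t)$. Since $\psi_{i-1}(\mu)=0$, inequality (6) becomes
$$\frac{\psi_i(s)}{|s-\mu|}\le\frac1\mu\cdot\frac{\psi_{i+1}(t)}{|t-\mu|}\qquad(t\ne\mu).$$
The map $t\mapsto s$ is a local homeomorphism fixing $\mu$. Hence $\kappa\le\kappa/\mu$, and so $\kappa=0$.

Thus $\psi_0(\mu)=\psi_0'(\mu)=0$, while $\psi_0>0$ elsewhere. It follows that $\psi_0$ is not affine on any interval with endpoint $\mu$. ∎

## 7. Diminished base loci of line bundles

In this section the ground field is $\mathbb C$, and the notation is independent of Sections 2–6.

For a class $D$ on a smooth projective variety, $\mathbf B_-(D)$ is the union of the stable base loci of the $\mathbb Q$-divisors $D+A$ with $A$ ample. It is a countable union of closed sets [ELMNP]. Since ampleness is an open condition, we have the following criterion.

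> $(*)$ A point $x$ lies outside $\mathbf B_-(D)$ if and only if $D$ is a limit of classes of effective $\mathbb Q$-divisors whose supports miss $x$.

It follows that $\mathbf B_-(D+D')\subset\mathbf B_-(D)\cup\mathbf B_-(D')$, and that $\mathbf B_-(g^*D)\subset g^{-1}\mathbf B_-(D)$ for any morphism $g$. Also, if a pseudo-automorphism $f$ is a local isomorphism at $x$, then $x\in\mathbf B_-(f^*D)$ if and only if $f(x)\in\mathbf B_-(D)$.

### 7.1. From algebraic classes to line bundles

The next construction combines Hermite's trace forms with split projective bundles over abelian varieties, as used in [Cu] and [Na].

**Proposition 8.** *Let $K\subset\mathbb R$ be a number field of degree $d$. Let $X$ be smooth and projective, and let $D\in N^1(X)\otimes K$ be pseudoeffective. Then there are a smooth projective variety $W$ of dimension $\dim X+3d-1$, a smooth surjection $q:W\to X$, a pseudoeffective line bundle $\xi$ on $W$, and a divisor $T$ containing no fibre of $q$, such that*
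$$q^{-1}\mathbf B_-(D)\subset\mathbf B_-(\xi)\subset q^{-1}\mathbf B_-(D)\cup T.$$

*Proof.* Write $K_{\mathbb R}=K\otimes_{\mathbb Q}\mathbb R=\mathbb R^{r_1}\times\mathbb C^{r_2}$. Let $e$ be the idempotent of the given real embedding. Choose $\gamma\in K$ positive at that embedding and negative at all other real embeddings. For $a\in K_{\mathbb R}$, consider the quadratic form
$$Q_a(x,y)=\operatorname{Tr}(ax^2)+\operatorname{Tr}(\gamma ay^2)\qquad\text{on }K_{\mathbb R}^2.$$
A nonzero component of $a$ at a complex place, or at another real place, makes $Q_a$ indefinite. So $Q_a$ is positive semidefinite exactly when $a\in\mathbb R_{\ge0}e$.

Let $\mathcal A$ be the product of $2d$ copies of an elliptic curve defined over $\mathbb Q$. Real symmetric $2d\times2d$ matrices give classes in $N^1(\mathcal A)_{\mathbb R}$, and rational matrices give rational classes. Such a class is pseudoeffective if and only if it is nef, if and only if the matrix is positive semidefinite. Fix a $\mathbb Q$-basis of $K^2$, and let $N(a)$ be the class given by $Q_a$.

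Write $D=\sum\theta_kD_k$ with $\theta_k\in K$ and $D_k$ integral. Put $D(a)=\sum\operatorname{Tr}(a\theta_k)D_k$, so that $D(e)=D$. On $V=X\times\mathcal A$ set
$$L(a)=\mathrm{pr}_1^*D(a)+\mathrm{pr}_2^*N(a).$$
This class is linear in $a$, and it is rational for $a\in K$. By restriction to a very general fibre $\{x\}\times\mathcal A$, it is pseudoeffective exactly when $a\in\mathbb R_{\ge0}e$.

Choose a $\mathbb Q$-basis $a_1,\dots,a_d$ of $K$ whose positive cone contains $e$. Scale it so that each $L(a_j)$ is the class of a line bundle $L_j$. Exactly one convex combination $L_*=\sum t_jL_j$ is pseudoeffective, and it is a positive multiple of $L(e)$. We have
$$\mathbf B_-(L_*)=\mathbf B_-(D)\times\mathcal A.$$
One inclusion holds because $N(e)$ is nef. The other follows by restricting to the fibres $X\times\{y\}$.

Let $p:W=\mathbb P(\bigoplus L_j)\to V$, $\xi=\mathcal O(1)$ and $q=\mathrm{pr}_1\circ p$. Let $T_j\in|\xi-p^*L_j|$ be the coordinate divisors, and let $T=\bigcup T_j$. Since $\xi\equiv p^*L_*+\sum t_jT_j$, the bundle $\xi$ is pseudoeffective and the second inclusion of the proposition holds.

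For the first inclusion, let $w\notin\mathbf B_-(\xi)$. Choose a divisor $A$ on $V$ with every $L_j+A$ ample, so that $\xi+p^*A$ is ample. For rational $\varepsilon\in(0,1)$, some multiple of
$$\xi+\varepsilon p^*A=(1-\varepsilon)\xi+\varepsilon(\xi+p^*A)$$
has a section that does not vanish at $w$. Now
$$H^0\big(W,m(\xi+\varepsilon p^*A)\big)=\bigoplus_{m_1+\dots+m_d=m}H^0\Big(V,\sum m_jL_j+m\varepsilon A\Big).$$
So for some convex combination $L_\varepsilon$ of the $L_j$, the class $L_\varepsilon+\varepsilon A$ has an effective representative that misses $p(w)$. Every limit point of $L_\varepsilon$ as $\varepsilon\to0$ is pseudoeffective, and so equals $L_*$. By $(*)$, $p(w)\notin\mathbf B_-(L_*)$. ∎

### 7.2. The Bedford–Cantat–Kim threefold

We recall the facts we need from [BCK, §2.2], with their parameter $\ell=2$. Take nonzero algebraic numbers $a,c$ with $2a^2+3ac+2c^2=0$. Then $a/c\notin\mathbb R$. Let $f=\Lambda\circ J$, where
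$$J[x]=[x_0^{-1}:x_1^{-1}:x_2^{-1}:x_3^{-1}],\qquad\Lambda[x]=[x_3:x_0+ax_3:x_1:x_2+cx_3].$$
Write $e_i$ for the coordinate points and $\Sigma_i$ for the coordinate planes or their strict transforms.

Blow up $e_1,e_2,e_3$, with exceptional divisors $E_1,E_2,E_3$. Then $f$ permutes four divisors cyclically:
$$\Sigma_0\dashrightarrow E_1\dashrightarrow\Sigma_2\dashrightarrow E_3\dashrightarrow\Sigma_0.$$
The orbit of $o_1=\Lambda(e_3)$ is $o_1,\dots,o_9=e_0$. It lies on the curves
$$\Sigma_0\cap\{ax_1=cx_3\},\quad E_1\cap\{ax_0=cx_2\},\quad\Sigma_2\cap\{cx_1=ax_3\},\quad E_3\cap\{cx_0=ax_2\}. \tag{9}$$

Blowing up the $o_j$, with exceptional divisors $P_j$, gives a threefold $X$ on which $f$ is a pseudo-automorphism. With the $E_i$ read as total transforms,
$$\begin{aligned}
f^*H&=3H-2E_1-2E_2-2E_3-2P_9, & f^*E_1&=H-E_1-E_2-E_3,\\
f^*E_2&=H-E_2-E_3-P_9, & f^*E_3&=H-E_1-E_3-P_9,\\
f^*P_1&=H-E_1-E_2-P_9, & f^*P_j&=P_{j-1}\quad(j\ge2).
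\end{aligned}$$
The spectral radius $\lambda>1$ of $f^*$ is a Salem number of degree $8$.

Diminished base loci of eigenclasses were studied in [Ba] and [Le]. Here the infinite-orbit argument of [BCK] gives an explicit example.

**Proposition 9.** *There is a pseudoeffective class $D\in N^1(X)\otimes\mathbb Q(\lambda)$ such that $\mathbf B_-(D)$ is not closed.*

*Proof.* The map $f^*$ preserves the closed movable cone. By the Perron–Frobenius theorem for cones [Bk], this cone contains a nonzero class
$$D=hH-\sum m_iE_i-\sum n_jP_j\qquad\text{with}\qquad f^*D=\lambda D.$$
Here $h=D\cdot H^2\ge0$. With $k=2h-m_1-m_2-m_3-n_1$, the eigenvector equations are $\lambda n_j=n_{j+1}$ for $j\le8$, and
$$\lambda h=h+k,\quad\lambda n_9=m_1+k,\quad\lambda m_1=m_2+k,\quad\lambda m_2=m_3+k,\quad\lambda m_3=n_1+k.$$
So $h-n_9,\ h-m_1,\ h-m_2,\ h-m_3,\ h-n_1$ is a geometric progression with ratio $\lambda$. The equation $k=(\lambda-1)h$ then gives $h=(1+\lambda^2)(h-m_1)$.

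Thus $h$ determines $D$, and we may normalize $h=1+\lambda^2$. All coefficients then lie in $\mathbb Q(\lambda)$. We have $m_3=1$ and $n_9=h-\lambda^{-1}$, and every $n_j$ is positive. The strict transform $B_0$ of the edge through $e_0$ and $e_3$ satisfies
$$D\cdot B_0\le h-m_3-n_9=\lambda^{-1}-1<0.$$
Hence $B_0\subset\mathbf B_-(D)$.

Next consider the following four curves, each with the indicated coordinate $t$:
$$R_0=\Sigma_2\cap E_3\ \ (x_1/x_0),\qquad R_1=E_3\cap\Sigma_0\ \ (x_1/x_2),$$
$$R_2=\Sigma_0\cap E_1\ \ (x_3/x_2),\qquad R_3=E_1\cap\Sigma_2\ \ (x_3/x_0).$$
If $y=f(x)$, then
$$\frac{y_1}{y_2}=\frac{x_1}{x_0}+a\frac{x_1}{x_3},\quad
\frac{y_3}{y_2}=\frac{x_1}{x_2}+c\frac{x_1}{x_3},\quad
\frac{y_3}{y_0}=\frac{x_3}{x_2}+c,\quad
\frac{y_1}{y_0}=\frac{x_3}{x_0}+a.$$
So $f$ maps $R_0\to R_1\to R_2\to R_3\to R_0$, sending $t$ to $t$, $t$, $t+c$ and $t+a$ respectively.

On the blow-up of the four vertices, $J$ is an automorphism of the complement of the six edges. The curves (9) contain no point of any $R_j$ with finite $t$. Hence $f$ is a local isomorphism of $X$ at every point of $R_j$ with $t\ne0,\infty$.

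Let $z_n\in R_0$ be the point $t=-n(a+c)$. Since $a/c\notin\mathbb R$, neither $-n(a+c)$ nor $-n(a+c)+c$ vanishes for $n\ge1$. So $f^4$ is a local isomorphism at $z_n$, sending it to $z_{n-1}$ and preserving $R_0$.

The curve $B_0\ne R_0$ passes through $z_0$. Pulling it back repeatedly gives irreducible curves $B_n\ne R_0$ with $z_n\in B_n\subset\mathbf B_-(D)$. Each $B_n$ meets $R_0$ in a finite set, so infinitely many of them are distinct. The closure of $\mathbf B_-(D)$ therefore contains a surface. But $D$ is a limit of movable classes, so by $(*)$ a very general point of that surface lies outside $\mathbf B_-(D)$. ∎

### 7.3. Proof of Theorem B

(1) Apply Proposition 8 to the class $D$ of Proposition 9. This gives $(W,\xi)$, defined over $\overline{\mathbb Q}$, with $\dim W=26$. Choose $x\in\overline{\mathbf B_-(D)}\setminus\mathbf B_-(D)$ and $w\in q^{-1}(x)\setminus T$. Then $w\notin\mathbf B_-(\xi)$. Since $q$ is open, $w$ lies in the closure of $\mathbf B_-(\xi)$. So $\mathbf B_-(\xi)$ is not closed.

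To make the bundle big we use the device of [Le]. Let $A$ be ample on $W$, and let $\xi'=\mathcal O(1)$ on $g:\mathbb P(\xi\oplus A)\to W$. There are disjoint sections $W_0\in|\xi'-g^*A|$ and $W_\infty\in|\xi'-g^*\xi|$, and $\xi'|_{W_0}=\xi$.

For $k\gg0$ the relation $(k+1)\xi'\sim(\xi'+kg^*A)+kW_0$ writes a multiple of $\xi'$ as ample plus effective. So $\xi'$ is big. The two sections give
$$\mathbf B_-(\xi')\subset W_0\cap g^{-1}\mathbf B_-(\xi),$$
and restriction to $W_0$ gives the opposite inclusion. Thus $\mathbf B_-(\xi')$ is not closed.

(2) By [Le, Theorem 1.1], the blow-up of $\mathbb P^3$ at nine very general points carries a pseudoeffective class whose diminished base locus is Zariski dense. This class is an eigenvector of an integer matrix, for a simple eigenvalue of degree at most $8$ [Le, §§4–5]. Proposition 8 gives a pseudoeffective line bundle $\xi$, in dimension at most $26$, with $\mathbf B_-(\xi)$ Zariski dense.

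Suppose $\rho^*\xi\equiv P+N$ with $P$ nef and $N$ effective, on a birational model that we may take smooth. Then $\mathbf B_-(\rho^*\xi)\subset\operatorname{Supp}N$. Pushing forward the divisors in $(*)$ shows that $\mathbf B_-(\xi)$ lies in the proper closed set $\rho(\operatorname{Supp}N\cup\operatorname{Exc}\rho)$. This contradicts density. ∎
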